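\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem*{mresult}{Main Result}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathsf{d}}
\DeclareMathOperator{\ends}{ends}

\title{Optimal Dimension Bounds for Long-Range Order in the\\ Random Field Ising Model on General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Consider a graph of bounded degree in which every set of $t$ vertices has $\Omega(\sqrt t\,\log^a t)$ boundary edges, for some $a>4$. We prove that the random field Ising model on such a graph has long-range order at low temperature and weak disorder. Up to the logarithm, this is the criterion predicted by Imry and Ma in 1975. It extends theorems of Imbrie, Bricmont and Kupiainen, and Ding and Zhuang from $\mathbb Z^d$ to every bounded-degree graph of isoperimetric dimension greater than two, and the value two is optimal. As consequences, we show that the model has an ordered phase on a vertex-transitive graph if and only if the graph is transient, and we obtain long-range order for the random field Potts model. The proof adapts a weighted counting scheme that Streit introduced for near-minimum circuits of regular matroids.
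\end{abstract}

\section{Introduction}

The \emph{random field Ising model} is a ferromagnet in which each vertex feels its own independent magnetic field. We ask which graphs remain magnetized when this field is weak. Imry and Ma \cite{IM75} proposed an answer by comparing two energies. Reversing the spins in a finite set $S$ breaks the bonds in its edge boundary $\partial S$, and gains a field energy of order $\sqrt{|S|}$. So order should survive whenever $|\partial S|$ is much larger than $\sqrt{|S|}$. On $\mathbb Z^d$ this happens for $d\geq3$, and there the prediction was proved by Imbrie \cite{Imb85} at zero temperature and by Bricmont and Kupiainen \cite{BK88} at low temperature. Ding and Zhuang \cite{DZ24} later found a short proof.

The comparison of Imry and Ma refers only to isoperimetry, whereas these proofs coarse-grain the lattice into cubes. A general graph has nothing to take the place of cubes. In this work we show that isoperimetry alone suffices, with no assumption of symmetry or of regular volume growth.

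Let $G=(V,E)$ be an infinite connected graph and let $h=(h_x)_{x\in V}$ be independent standard Gaussians. For a finite $\Lambda\subseteq V$, consider configurations $\sigma\in\{\pm1\}^V$ equal to $+1$ outside $\Lambda$, and put
\[
H_h(\sigma)\triangleq-\sum_{xy\in E:\,\{x,y\}\cap\Lambda\neq\varnothing}\sigma_x\sigma_y-\eps\sum_{x\in\Lambda}h_x\sigma_x,
\qquad
\mu^+_{\Lambda,h}(\sigma)\propto e^{-\beta H_h(\sigma)}.
\]
Here $\eps>0$ is the strength of the disorder and $\beta>0$ is the inverse temperature. Define $\mu^-_{\Lambda,h}$ likewise, with $-1$ outside $\Lambda$. By the FKG inequality these measures have monotone limits $\mu_h^\pm$ as $\Lambda\uparrow V$, and the Gibbs measure is unique exactly when $\mu_h^+=\mu_h^-$ (see \cite{Bov06}). We say there is \emph{long-range order} if $\mu_h^+\neq\mu_h^-$ almost surely. Our hypothesis on the graph is that
\begin{equation}\label{eq:iso}
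|\partial S|\geq c_0\sqrt{|S|}\,\bigl(1+\ln|S|\bigr)^a\qquad\text{for every finite nonempty }S\subseteq V.
\end{equation}

\begin{mresult}
Let $G$ have maximum degree at most $\Delta$ and satisfy~\eqref{eq:iso} for some $c_0>0$ and $a>4$. There is $c=c(\Delta,c_0,a)>0$ such that, for all $\eps\leq c$ and $\beta\geq1/c$, every finite $\Lambda\subseteq V$ and every $o\in\Lambda$,
\[
\Pr\Bigl[\mu^+_{\Lambda,h}(\sigma_o=-1)>e^{-\beta/8}\Bigr]\leq e^{-c/\eps^2}.
\]
Moreover, there is long-range order for all such $\eps$ and $\beta$.
\end{mresult}

The proof also covers symmetric bounded fields and unequal couplings, as explained in Remark~\ref{remark:ext}.

The square root in~\eqref{eq:iso} cannot be lowered. The square lattice satisfies~\eqref{eq:iso} with $a=0$, and Aizenman and Wehr \cite{AW90} proved that it has no long-range order for any $\eps>0$. Recall that the \emph{isoperimetric dimension} of $G$ is the supremum of those $d$ for which $\inf_S|\partial S|/|S|^{1-1/d}>0$. We therefore obtain the exact dimension that guarantees order.

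\begin{corollary}\label{cor:dim}
Every bounded-degree graph of isoperimetric dimension greater than two has long-range order for all sufficiently small $\eps$ and large $\beta$. This fails for some graphs of dimension exactly two.
\end{corollary}

We do not determine the best power of the logarithm: the range $0<a\leq4$ in~\eqref{eq:iso} is left open.

\paragraph{Implications.}
For vertex-transitive graphs the logarithmic gap is harmless, and we obtain a complete classification.

\begin{theorem}\label{thm:transitive}
Let $G$ be an infinite, connected, locally finite, vertex-transitive graph. If simple random walk on $G$ is transient, there is long-range order for all sufficiently small $\eps$ and large $\beta$. If it is recurrent, then for all $\eps,\beta>0$ the Gibbs measure is almost surely unique.
\end{theorem}

The recurrent half is a routine extension of \cite{AW90}. On nonamenable graphs the transient half follows from \cite{DZ24} and a union bound. The new content is the amenable case, which includes the Cayley graphs of the Heisenberg, lamplighter and Grigorchuk groups. We know of no earlier proof of order on these graphs.

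The second application concerns the $q$-state Potts model. Now $\sigma\in(\mathbb Z/q\mathbb Z)^V$ vanishes outside $\Lambda$, there is an independent standard Gaussian $h_{x,i}$ for each vertex $x$ and color $i$, and $\mu^0_{\Lambda,h}(\sigma)\propto e^{-\beta H_h(\sigma)}$ with
\[
H_h(\sigma)\triangleq\bigl|\{xy\in E\mid\sigma_x\neq\sigma_y\}\bigr|-\eps\sum_{x\in\Lambda}h_{x,\sigma_x}.
\]
Ding and Zhuang proved the following for $\mathbb Z^d$ with $d\geq3$.

\begin{theorem}\label{thm:potts}
Let $G$ be as in the main result and let $q\geq2$. There is $c=c(\Delta,c_0,a,q)>0$ such that, for all $\eps\leq c$ and $\beta\geq1/c$, every finite $\Lambda$ and every $o\in\Lambda$,
\[
\Pr\bigl[\mu^0_{\Lambda,h}(\sigma_o\neq0)>e^{-c\beta}\bigr]\leq e^{-c/\eps^2}.
\]
\end{theorem}

\paragraph{Overview}
As in \cite{DZ24}, we use a Peierls argument that reverses both the spins and the field on a set $A$. The resulting change in free energy must be small compared with $|\partial A|$, simultaneously for all sets $A$ that are used. By chaining, it is enough to approximate these sets at every scale by a sufficiently small family. On $\mathbb Z^d$ one can do this for all contours around $o$ \cite{Cha83,FFS84}. In general one cannot. For instance, the free product $\mathbb Z^3*(\mathbb Z/2\mathbb Z)$ has $e^{\Omega(L^2)}$ disjoint cubes of side $L$ within distance $L^2$ of $o$, and the largest field sum among them has order $L^{5/2}$. Joining that cube to $o$ by a path gives a contour with only $O(L^2)$ edges. So we must choose the sets $A$ more carefully, and then count their approximations without cubes.

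We organize this count as Streit \cite{Str26} organizes the count of near-minimum circuits in a regular matroid, refining work of Gurjar and Vishnoi \cite{GV}. There a circuit is a symmetric difference of parts indexed by a tree. The heavy parts are selected, and each receives a local estimate whose exponent is proportional to its own weight. Because the weights add, these estimates multiply with no loss in the exponent. The lower bound on the weight of a selected part then pays for the choice of the selected nodes. In our setting the weight of a set is the size of its boundary. Lemma~\ref{lem:assign} constructs the tree, Proposition~\ref{prop:sketch} is the local estimate, and Proposition~\ref{prop:cover} multiplies these estimates, once for each scale. We use the method of \cite{Str26}, but none of its theorems.

Two further ingredients are needed. First, no structure theorem supplies the parts. We obtain them by minimizing a slightly superadditive cost, so that no portion of a part can be split off cheaply. Second, the estimates in \cite{Str26} are powers of the size of the ground set, while ours must not depend on $|\Lambda|$. Lemma~\ref{lem:sampling} shows that a part is approximately determined by a sparse sample of vertices, but we still have to say where these vertices are. For this, Lemma~\ref{lem:lengths} builds a metric at each scale by a minimax argument, and Lemma~\ref{lem:windows} shows that each sample lies close to a sparser one or to a boundary that is already known.

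Section~\ref{sec:lb} proves uniqueness on transitive graphs of at most quadratic growth, and Section~\ref{sec:app} deduces Theorems~\ref{thm:transitive} and~\ref{thm:potts}.

\paragraph{Related Work}
The coarse-graining estimate used in \cite{DZ24} is due to Chalker \cite{Cha83} and to Fisher, Fr\"ohlich, and Spencer \cite{FFS84}. On $\mathbb Z^d$, Ding, Liu, and Xia \cite{DLX24} extended long-range order to every temperature below the critical one, which we do not attempt here. Order is also known for power-law interactions on lattices \cite{ABM23,DHM24} and on regular trees \cite{BRZ98}. Each of these works uses the particular geometry of its graph. The criterion of \cite{IM75} is a physical prediction made for lattices, and~\eqref{eq:iso} is our formulation of it for graphs.

Without a field, the corresponding problem is the question of Benjamini and Schramm \cite{BS96} whether isoperimetric dimension greater than one forces a percolation phase transition. Duminil-Copin, Goswami, Raoufi, Severo, and Yadin \cite{DGRSY20} treated dimension greater than four, and Easo, Severo, and Tassion \cite{EST25} treated dimension greater than two by counting minimal cutsets. The question has since been answered; see Hartarsky, Severo, and Teixeira \cite{HST26}, whose argument handles weighted graphs and also imposes a cohesion condition on cuts. Diskin, Lichev, Radhakrishnan, Sudakov, and Verhoeven \cite{DLRSV26} count fingerprints of sets with small boundary in their study of anchored isoperimetry. An exponential bound on the number of contours does not by itself control a random field. For that, the exponent has to decay with the scale of approximation.

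\section{Preliminaries}\label{sec:prelim}

In this section and the next, $G$ is as in the main result. We fix a finite $\Lambda\subseteq V$, a vertex $o\in\Lambda$, and a parameter $\eta\in(0,1)$. All vertex sets are subsets of $\Lambda$, but boundaries are always taken in $G$. The letter $K$ denotes a positive constant that may change between occurrences. It depends only on $\Delta,c_0,a,\eta$, and never on $\Lambda$ or $o$.

We write $E[S]$ for the edges inside $S$, $E(S,S')$ for the edges between disjoint sets $S$ and $S'$, and $\ends(S)$ for the vertices of $\Lambda$ incident to an edge of $\partial S$. The \emph{weight} of $S$ is $|\partial S|$. It is at least one if $S\neq\varnothing$ and is at most $\Delta|S|$. Note that $\partial(S\sd S')=\partial S\sd\partial S'$.

Let $\lambda(t)\triangleq1+\ln t$ and $\psi_j\triangleq c_02^{j/2}\lambda(2^j)^a$ for integers $j\geq0$. Since $\sqrt t/\lambda(t)^a$ is eventually increasing, \eqref{eq:iso} gives numbers $r_j=K2^{j/2}(j+1)^{-a}$ such that
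\begin{equation}\label{eq:small}
|S|\leq2^j\implies|S|\leq r_j|\partial S|,
\qquad\qquad
|S|\geq2^j\implies|\partial S|\geq\psi_j.
\end{equation}
At scale $j$, our approximation error and our counting exponent per unit of weight will be
\[
\rho_j\triangleq K_0\,2^{j/2}(j+1)^{1-a}
\qquad\text{and}\qquad
\gamma_j\triangleq2^{-j/2}(j+1)^{5-a}.
\]
We fix the constant $K_0$ so large that, for all $j\geq0$,
\begin{equation}\label{eq:rho}
\rho_j\geq\max\Bigl\{1,\;256\,r_j\bigl(1+512\ln(1+256\Delta2^j)\bigr)\Bigr\}.
\end{equation}
From the definitions,
\begin{equation}\label{eq:scales}
\rho_{j+1}\leq\sqrt2\,\rho_j,\qquad
\rho_j2^{-j}(j+1)^4=K_0\gamma_j,\qquad
\sum_{i\geq j}\gamma_i\leq K\gamma_j,\qquad
\psi_j\gamma_j\geq\frac{(j+1)^5}{K}.
\end{equation}
We also use the standard estimate that, for real $k>0$,
\begin{equation}\label{eq:binom}
\text{a set of size at most $N$ has at most $\bigl(e(1+N/k)\bigr)^k$ subsets of size at most $k$.}
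\end{equation}

A \emph{length function} is a map $\ell:E[\Lambda]\to[0,1]$, extended additively to sets of edges. The ball $B_\ell(x,R)$ consists of the vertices joined to $x$ by a path in $\Lambda$ of length at most $R$. Our length functions come from the \emph{Jaccard distance} of a random set $Z\subseteq\Lambda$. It is defined by $\dd(x,x)=0$ and
\[
\dd(x,y)\triangleq\frac{\Pr[\mathbf 1_Z(x)\neq\mathbf 1_Z(y)]}{\Pr[x\in Z\text{ or }y\in Z]}\qquad(x\neq y),
\]
where $0/0$ is read as $1$. The proof of the triangle inequality below is the min-hash argument of Broder \cite{Bro97}.

\begin{lemma}\label{lem:jaccard}
The Jaccard distance is a pseudometric, and it has the following properties.
\begin{enumerate}
\item $\Ex\sum_{xy\in E[Z]}\dd(x,y)\leq\Ex|\partial Z|$.
\item If $\dd(x,y)\leq1/2$, then $\Pr[\mathbf 1_Z(x)\neq\mathbf 1_Z(y)]\leq2\,\dd(x,y)\Pr[x\in Z]$.
\item If $s\geq1$ and always $|Z|\leq s$, then for each $x$ at most $2s$ vertices $y$ satisfy $\dd(x,y)\leq1/2$.
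\end{enumerate}
\end{lemma}
\begin{proof}
A vertex with $\Pr[x\in Z]=0$ is at distance one from all others, and every assertion about it is trivial. For the other vertices, draw independent copies $Z_1,Z_2,\ldots$ of $Z$ and let $i(x)$ be the first index with $x\in Z_{i(x)}$. Then $\dd(x,y)=\Pr[i(x)\neq i(y)]$, which gives the triangle inequality.

For 1., sum $\Pr[x,y\in Z]\,\dd(x,y)\leq\Pr[xy\in\partial Z]$ over the edges $xy$. Next, if $\dd(x,y)\leq1/2$, then
\[
\Pr[x\in Z]\geq\Pr[x,y\in Z]\geq\tfrac12\Pr[x\in Z\text{ or }y\in Z]\geq\tfrac12\Pr[x\in Z].
\]
This gives 2. It also gives $\Pr[y\in Z\mid x\in Z]\geq1/2$. These conditional probabilities sum to at most $s$, so 3.\ follows.
\end{proof}

The next lemma is a form of region growing \cite{LR99,GVY96}.

\begin{lemma}\label{lem:grow}
Let $\ell$ be a length function, $R>0$, and $x\in Z\subseteq\Lambda$. If $|Z\cap B_\ell(x,2R)|\leq s$, then there is a set $S$ with $x\in S\subseteq Z\cap B_\ell(x,2R)$ and
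\[
|E(S,Z\setminus S)|\leq\frac{\ln(1+\Delta s/R)}{R}\;\ell\bigl(E[S]\cup E(S,Z\setminus S)\bigr).
\]
\end{lemma}
\begin{proof}
For $0\leq t\leq2R$, let $S_t$ be the set of vertices joined to $x$ by a path in $Z$ of length at most $t$. Put $b(t)=|E(S_t,Z\setminus S_t)|$ and $f(t)=\int_0^tb$. An edge $e$ is counted by $b$ during an interval of length at most $\ell(e)$, and only once it meets the growing set. Hence
\[
f(t)\leq\ell\bigl(E[S_t]\cup E(S_t,Z\setminus S_t)\bigr)\leq\Delta s.
\]
If $b(t)=0$ for some $t$, take $S=S_t$. Otherwise $f(R)\geq R$, and so $\int_R^{2R}b/f=\ln\bigl(f(2R)/f(R)\bigr)\leq\ln(\Delta s/R)$. Thus some $t\in[R,2R]$ has $b(t)\leq R^{-1}\ln(1+\Delta s/R)f(t)$, and we take $S=S_t$.
\end{proof}

Finally, let $F(h)\triangleq\beta^{-1}\ln\sum_\sigma e^{-\beta H_h(\sigma)}$, where the sum is over configurations equal to $+1$ outside $\Lambda$. Write $h^A$ and $\sigma^A$ for the result of reversing all signs on $A$.

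\begin{lemma}[\cite{DZ24}]\label{lem:dz}
The variables $X_A\triangleq F(h^A)-F(h)$ satisfy $X_\varnothing=0$ and, for all $A\neq A'$ and $t>0$,
\begin{equation}\label{eq:subg}
\Pr\bigl[|X_A-X_{A'}|>t\bigr]\leq2\exp\left(-\frac{t^2}{8\eps^2|A\sd A'|}\right).
\end{equation}
\end{lemma}
\begin{proof}
Condition on the field outside $A\sd A'$. Then $h^A$ and $h^{A'}$ have the same law, so $X_A-X_{A'}$ has mean zero. Each partial derivative of $F$ is at most $\eps$ in absolute value, so $X_A-X_{A'}$ is a $2\eps\sqrt{|A\sd A'|}$-Lipschitz function of the remaining coordinates. Gaussian concentration gives~\eqref{eq:subg}.
\end{proof}

\section{Counting Coarse-Grained Contours}\label{sec:mr}

We now prove the main result. We first choose the sets to be reversed, then approximate their parts, and finally combine these approximations.

\subsection{Assigning Configurations to Trees of Pieces}

Our parts are sets from which no portion can be split off, and to which no portion can be added, without creating many new boundary edges.

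\begin{definition}[Piece]\label{def:piece}
A nonempty $P\subseteq\Lambda$ is a \emph{piece} if every $S\subseteq\Lambda$ with $1\leq|\partial S|\leq|\partial(P\sd S)|$ satisfies
\[
|\partial S\setminus\partial P|\geq\frac{|\partial S|}{10\,\lambda(|\partial S|)^2}.
\]
We write $\mathscr P_m(x)$ for the family of pieces of weight exactly $m$ that contain $x$.
\end{definition}

\begin{definition}[Tree of Pieces]\label{def:tree}
For an integer $n\geq1$, an \emph{$n$-tree} is a finite rooted tree $T$, with a piece $P_u$ at each node $u$, satisfying the following conditions.
\begin{enumerate}
\item The piece at the root contains $o$.
\item $\partial P_u\cap\partial P_{u'}\neq\varnothing$ whenever $u'$ is a child of $u$.
\item Let $\tau$ be the largest depth of a node. For each integer $k\geq0$, the pieces at depth at most $\tau-k$ have total weight at most $(1+\eta)^{-k}n$.
\end{enumerate}
Let $\mathscr A_n$ be the family of all sets $\mathop{\triangle}_{u\in T}P_u$ arising from $n$-trees.
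\end{definition}

Observe that $\mathscr A_n\subseteq\mathscr A_{n+1}$. We will apply the next lemma to the set $M$ of minus spins. The cost function in its proof is of the kind used for well-linked decompositions \cite{Rac02,CKS05}.

\begin{lemma}\label{lem:assign}
For every $M\subseteq\Lambda$ containing $o$, there are $n\geq1$ and $A\in\mathscr A_n$ such that $|\partial A|\geq n/2$ and $|\partial A\setminus\partial M|\leq\eta n$.
\end{lemma}
\begin{proof}
Let $g(t)=2t-t/\lambda(t)$ for $t\geq1$, and $g(0)=0$. On $[1,\infty)$ we have $t\leq g(t)\leq2t$ and $0<g'\leq2$. Among all ways of writing $M=P_1\sd\cdots\sd P_k$ with nonempty $P_i\subseteq\Lambda$, choose one minimizing $\sum_ig(|\partial P_i|)$. A minimizer exists because $\Lambda$ is finite and each term is at least one.

\begin{claim}
Every $P_i$ is a piece.
\end{claim}
\begin{proof}[Proof of Claim]
Let $P=P_i$, and suppose $y=|\partial S|$ and $y'=|\partial(P\sd S)|$ satisfy $1\leq y\leq y'$. With $b=|\partial S\setminus\partial P|$ we have $y+y'=|\partial P|+2b$. Replacing $P$ by the two sets $S$ and $P\sd S$ cannot lower the cost, so
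\[
g(y+y')\leq g(|\partial P|)+4b\leq g(y)+g(y')+4b.
\]
On the other hand,
\[
g(y+y')-g(y)-g(y')\geq\frac{y}{\lambda(y)}-\frac{y}{\lambda(2y)}=\frac{y\ln2}{\lambda(y)\lambda(2y)}\geq\frac{2y}{5\lambda(y)^2}.
\]
Hence $b\geq y/(10\lambda(y)^2)$.
\end{proof}

Some $P_i$ contains $o$, say $P_1$. Call two indices adjacent if the boundaries of their pieces share an edge. Let $I_t$ be the set of indices within distance $t$ of $1$, and let $n_t=\sum_{i\in I_t}|\partial P_i|$. Take the least $\tau\geq0$ with $n_{\tau+1}\leq(1+\eta)n_\tau$, and set
\[
n=n_\tau,\qquad A=\mathop{\triangle}_{i\in I_\tau}P_i.
\]
Since $n_{t+1}>(1+\eta)n_t$ for $t<\tau$, a breadth-first search tree on $I_\tau$ has largest depth $\tau$ and is an $n$-tree. So $A\in\mathscr A_n$.

We may replace the pieces indexed by $I_\tau$ by the single set $A$, or by nothing if $A$ is empty. This cannot lower the cost, and therefore
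\[
n\leq\sum_{i\in I_\tau}g(|\partial P_i|)\leq g(|\partial A|)\leq2|\partial A|.
\]
Finally, an edge of $\partial A\setminus\partial M$ lies in both $\partial A$ and $\partial(A\sd M)$. So it lies in $\partial P_i\cap\partial P_{i'}$ for some $i\in I_\tau$ and $i'\notin I_\tau$, which forces $i'\in I_{\tau+1}$. There are at most $n_{\tau+1}-n_\tau\leq\eta n$ such edges.
\end{proof}

\subsection{Reduction to Counting Sparse Samples}

This subsection approximates a single piece. We begin with a substitute for cubes. In $\mathbb Z^d$, if every edge is given length $s^{-1/d}$, then the total length inside a set of at most $s$ vertices is bounded by a constant times its weight, while unit balls contain only $O(s)$ vertices. Every graph of bounded degree has lengths with similar properties.

\begin{lemma}\label{lem:lengths}
For every integer $s\geq1$ there is a length function $\ell_s$ such that:
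\begin{enumerate}
\item $\ell_s(E[S])\leq2|\partial S|$ whenever $|S|\leq s$.
\item $|B_{\ell_s}(x,R)|\leq2(4\Delta s)^{4R+1}$ for all $x\in\Lambda$ and $R>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathscr S$ be the family of nonempty subsets of $\Lambda$ of size at most $s$. Each probability distribution $\nu$ on $\mathscr S$ has a Jaccard distance $\dd$, whose restriction to edges is a length function $\ell^\nu$.

We claim that some finite convex combination $\ell_s$ of the functions $\ell^\nu$ satisfies $\ell_s(E[S])<|\partial S|+1$ for all $S\in\mathscr S$. Otherwise the convex hull of the vectors $\bigl(\ell^\nu(E[S])-|\partial S|\bigr)_{S\in\mathscr S}$ misses the open convex set $(-\infty,1)^{\mathscr S}$. A separating functional has nonnegative coefficients, so it can be normalized to a probability distribution $\nu_0$. Then
\[
\sum_{S\in\mathscr S}\nu_0(S)\bigl(\ell^\nu(E[S])-|\partial S|\bigr)\geq1\qquad\text{for every }\nu.
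\]
Taking $\nu=\nu_0$ contradicts Lemma~\ref{lem:jaccard}.1. This proves the claim, and with it 1.

For 2., first consider a path of $\ell^\nu$-length at most $R$. Break it each time the length since the previous break exceeds $1/2$. This gives at most $2R+1$ segments. By the triangle inequality, a segment starting at $y$ ends in the set $\{y'\mid\dd(y,y')\leq1/2\}$ or at a neighbor of that set. By Lemma~\ref{lem:jaccard}.3 this leaves at most $4\Delta s$ possible ends, one of which is $y$ itself. Hence
\[
|B_{\ell^\nu}(x,R)|\leq(4\Delta s)^{2R+1}.
\]
Now view $\ell_s$ as the expectation of $\ell^\nu$ for a random $\nu$. By Markov's inequality applied to the length of a path, each vertex of $B_{\ell_s}(x,R)$ lies in $B_{\ell^\nu}(x,2R)$ with probability at least $1/2$. So $|B_{\ell_s}(x,R)|\leq2\,\Ex|B_{\ell^\nu}(x,2R)|$, which gives 2.
\end{proof}

These lengths let us locate the difference of two pieces from a sparse subset of it. Given sets $N_j(x)$, we write $N_j(X)=\bigcup_{x\in X}N_j(x)$.

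\begin{lemma}\label{lem:windows}
For $j\geq0$ and $x\in\Lambda$ there are sets $N_j(x)\ni x$, of size at most $\exp(K(j+1)^4)$, with the following property. For all $m$ and $x_0$ and all $P,Q\in\mathscr P_m(x_0)$, there is $X\subseteq P\sd Q$ such that
\[
|X|\leq2^{-j}|P\sd Q|\qquad\text{and}\qquad P\sd Q\subseteq N_j\bigl(X\cup\ends(Q)\cup\{x_0\}\bigr).
\]
\end{lemma}
\begin{proof}
For an integer $s\geq1$, let $R_s=40\ln(1+\Delta s)\lambda(\Delta s)^2$. Call $W_s(x)=B_{\ell_s}(x,2R_s)$ the \emph{window} of $x$.

\begin{claim}\label{claim:loose}
If $x\in Z$ and $|Z\cap W_s(x)|\leq s$, then there is a set $S$ with $x\in S\subseteq Z\cap W_s(x)$ and
\[
|E(S,Z\setminus S)|<\frac{|\partial S|}{10\,\lambda(|\partial S|)^2}.
\]
\end{claim}
\begin{proof}[Proof of Claim]
Take $S$ from Lemma~\ref{lem:grow} with $\ell=\ell_s$ and $R=R_s\geq1$. Since $|S|\leq s$ and lengths are at most one, Lemma~\ref{lem:lengths}.1 gives $\ell_s(E[S]\cup E(S,Z\setminus S))\leq3|\partial S|$. Thus $|E(S,Z\setminus S)|\leq3|\partial S|/(40\lambda(\Delta s)^2)$. The claim follows because $|\partial S|\leq\Delta s$.
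\end{proof}

\begin{claim}\label{claim:diam}
If $P$ is a piece with $|P|\leq s$ and $x\in P$, then $P\subseteq B_{\ell_s}(x,4R_s)$.
\end{claim}
\begin{proof}[Proof of Claim]
Otherwise two vertices of $P$ have disjoint windows. Applying Claim~\ref{claim:loose} to each of them, with $Z=P$, gives two disjoint subsets of $P$. One of these, say $S$, satisfies $|\partial S\cap\partial P|\leq|\partial P|/2$. Then $|\partial S|\leq|\partial(P\sd S)|$ and $\partial S\setminus\partial P=E(S,P\setminus S)$. This contradicts Definition~\ref{def:piece}.
\end{proof}

Now put $s=2^j$ and $s'=\lceil(2\Delta s/c_0)^2\rceil$, and define
\[
N_j(x)=B_{\ell_s}(x,4R_s)\cup B_{\ell_{s'}}(x,4R_{s'}).
\]
Both radii are at most $K(j+1)^3$, so Lemma~\ref{lem:lengths}.2 gives the required size. If $m<2\Delta s$, then~\eqref{eq:iso} gives $|P|,|Q|\leq s'$. In this case $P\cup Q\subseteq N_j(x_0)$ by Claim~\ref{claim:diam}, and we take $X=\varnothing$.

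Suppose $m\geq2\Delta s$ and let $Z=P\sd Q$. Choose a maximal $X\subseteq Z$ whose windows $W_s(x)$ are pairwise disjoint and avoid $\ends(Q)$. By maximality, the window of any vertex of $Z$ meets $\ends(Q)$ or the window of a member of $X$. Hence $Z\subseteq N_j(X\cup\ends(Q))$.

It remains to show that $|Z\cap W_s(x)|>s$ for each $x\in X$, since this gives $|X|\leq|Z|/s$. If this fails for some $x$, take $S$ from Claim~\ref{claim:loose}. No edge of $\partial S$ lies in $\partial Q$, because $S$ avoids $\ends(Q)$. So every edge from $S$ to $V\setminus Z$ lies in $\partial Z\setminus\partial Q\subseteq\partial P$, and
\[
\partial S\setminus\partial P\subseteq E(S,Z\setminus S).
\]
Also $|\partial(P\sd S)|\geq m-\Delta s\geq\Delta s\geq|\partial S|$. This again contradicts Definition~\ref{def:piece}.
\end{proof}

Applying the lemma at all coarser scales bounds the number of places where the difference can lie.

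\begin{lemma}\label{lem:containers}
Fix $Q\in\mathscr P_m(x_0)$ and $j\geq0$. There is a family of at most $\exp(Km\gamma_j)$ sets, each of size at most $m\exp(K(j+1)^4)$, with the following property. For every $P\in\mathscr P_m(x_0)$ with $|P\sd Q|\leq m\rho_j$, some member of the family contains $(P\sd Q)\cup\ends(Q)$.
\end{lemma}
\begin{proof}
Let $v=m\rho_j\geq m$. For each such $P$ and each $i\geq j$, let $X_i$ be the set given by Lemma~\ref{lem:windows} at scale $i$, and put $C_i=N_i(X_i\cup\ends(Q)\cup\{x_0\})$. Then
\[
|X_i|\leq v2^{-i},\qquad X_i\subseteq P\sd Q\subseteq C_{i+1},\qquad|C_i|\leq4v\exp(K(i+1)^4).
\]
We have $X_i=\varnothing$ once $2^i>v$. Given $X_{i+1}$, the estimate~\eqref{eq:binom} leaves at most $\exp(Kv2^{-i}(i+1)^4)$ choices for $X_i$. Multiplying over $i\geq j$ and using~\eqref{eq:scales}, the number of possible sets $C_j$ is at most
\[
\exp\bigl(Kv2^{-j}(j+1)^4\bigr)\leq\exp(Km\gamma_j).
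\]
These sets form the required family.
\end{proof}

Next we show that sets which are far apart can be distinguished by a sparse sample. Bounding a packing by its traces on a random sample is an idea of Dudley \cite{Dud78}. Here isoperimetry controls how dense the sample must be.

\begin{lemma}\label{lem:sampling}
Let $m\geq1$, $j\geq0$ and $v=m\rho_j$. Let $\mathscr Z$ be a nonempty family of sets with $|Z|\leq v$ and $|\partial Z|\leq2m$, such that $|Z\sd Z'|>v/4$ for distinct members. Then there is $Y\subseteq\Lambda$ such that the traces $Z\cap Y$, for $Z\in\mathscr Z$, include more than $|\mathscr Z|/2$ distinct sets of size at most $25v2^{-j}$.
\end{lemma}
\begin{proof}
Put $s=2^j$ and $\theta=1/128$. Let $Z$ be uniformly distributed on $\mathscr Z$, let $\dd$ be its Jaccard distance, and let $\ell$ be the restriction of $\dd$ to edges. Write $D(x)=\{y\in\Lambda\mid\dd(x,y)\leq\theta\}$, and note that $B_\ell(x,\theta)\subseteq D(x)$. Call $x$ \emph{poor} if $|D(x)|\leq s$.

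\begin{claim}\label{claim:poor}
The expected number of poor vertices in $Z$ is at most $\theta v$.
\end{claim}
\begin{proof}[Proof of Claim]
Set $Z_1=Z$. While $Z_i$ contains a poor vertex, apply Lemma~\ref{lem:grow} to that vertex and to $Z_i$ with $R=\theta/2$. Call the resulting set $S_i$, and let $Z_{i+1}=Z_i\setminus S_i$. The sets $S_i$ have size at most $s$ and cover the poor vertices of $Z$. The edge sets $E[S_i]\cup E(S_i,Z_{i+1})$ are disjoint subsets of $E[Z]$, so
\[
\sum_i|\partial S_i|\leq|\partial Z|+2\sum_i|E(S_i,Z_{i+1})|\leq2m+512\ln(1+256\Delta s)\,\ell(E[Z]).
\]
By~\eqref{eq:small} we have $\sum_i|S_i|\leq r_j\sum_i|\partial S_i|$, and by Lemma~\ref{lem:jaccard}.1 we have $\Ex\,\ell(E[Z])\leq2m$. Now~\eqref{eq:rho} gives $\Ex\sum_i|S_i|\leq m\rho_j/128$.
\end{proof}

Independently of $Z$, put each vertex of $\Lambda$ into $Y$ independently with probability $\min\{1,5/s\}$. Fix an ordering of $\Lambda$. Let $\widehat Z$ consist of those $x$ for which $D(x)\cap Y$ is nonempty and its first element lies in $Z$. For fixed $Y$, the set $\widehat Z$ is determined by the trace $Z\cap Y$.

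Condition on $Y$. If $D(x)$ meets $Y$, then $x\in Z\sd\widehat Z$ with probability at most $2\theta\Pr[x\in Z]$, by Lemma~\ref{lem:jaccard}.2. Otherwise $x\in Z\sd\widehat Z$ with probability $\Pr[x\in Z]$. When $x$ is not poor, the second case has probability at most $e^{-5}\leq\theta$. Together with Claim~\ref{claim:poor}, this gives
\[
\Ex|Z\sd\widehat Z|\leq2\theta v+\theta v+\theta v=\frac v{32}.
\]
We also have $\Ex|Z\cap Y|\leq5v/s$. By Markov's inequality, the two bounds
\[
|Z\sd\widehat Z|\leq v/8\qquad\text{and}\qquad|Z\cap Y|\leq25v/s
\]
hold together with probability at least $1-\frac14-\frac15>\frac12$. So for some $Y$ they hold for more than half of the members of $\mathscr Z$. Two such members with the same trace differ in at most $v/4$ vertices, and hence are equal.
\end{proof}

We can now state the local estimate. It describes a piece by an approximation $Q$ together with a set $U$ containing all the vertices at which other pieces may be attached. The exponent is proportional to $m$, with no additive term.

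\begin{proposition}\label{prop:sketch}
There is a constant $K_1$ with the following property. For all $m\geq1$, $x\in\Lambda$ and $j\geq0$, there is a family $\mathscr K_j(m,x)$ of at most $\exp(K_1m\gamma_j)$ pairs $(Q,U)$ of subsets of $\Lambda$ such that:
\begin{enumerate}
\item Every pair satisfies $|U|\leq m\exp(K_1(j+1)^4)$.
\item For every $P\in\mathscr P_m(x)$, some pair satisfies $|P\sd Q|\leq m\rho_j$ and $\ends(P)\subseteq U$. If $j=0$, this pair can be chosen with $Q=P$.
\end{enumerate}
\end{proposition}
\begin{proof}
Assume $\mathscr P=\mathscr P_m(x)$ is nonempty. For $Q\in\mathscr P$, let $\mathscr B_j(Q)$ consist of those $P\in\mathscr P$ with $|P\sd Q|\leq m\rho_j$. Let $L_j(Q)$ be the number of sets of size at most $25m\rho_j2^{-j}$ that lie in $P\sd Q$ for some $P\in\mathscr B_j(Q)$. Each of these is a subset of a set from Lemma~\ref{lem:containers}. So~\eqref{eq:binom} and~\eqref{eq:scales} give
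\begin{equation}\label{eq:traces}
L_j(Q)\leq\exp(Km\gamma_j).
\end{equation}

By downward induction on $j$, we construct families $\mathscr N_j\subseteq\mathscr P$ such that the sets $\mathscr B_j(Q)$ with $Q\in\mathscr N_j$ cover $\mathscr P$. For all large $j$ we have $m\rho_j\geq|\Lambda|$, and a single piece suffices. Given $\mathscr N_j$ with $j\geq1$, choose in each $\mathscr B_j(Q)$ a maximal subfamily whose members pairwise differ in more than $m\rho_j/4$ vertices. Lemma~\ref{lem:sampling}, applied to the corresponding sets $P\sd Q$, shows that this subfamily has at most $2L_j(Q)-1\leq L_j(Q)^2$ members. Let $\mathscr N_{j-1}$ be the union of these subfamilies over $Q\in\mathscr N_j$. It has the covering property by maximality, since $\rho_j/4\leq\rho_{j-1}$. By~\eqref{eq:traces} and~\eqref{eq:scales},
\[
\ln|\mathscr N_j|\leq Km\sum_{i>j}\gamma_i\leq Km\gamma_j.
\]

For $j\geq1$, take all pairs $(Q,U)$ in which $Q\in\mathscr N_j$ and $U$ is a set from Lemma~\ref{lem:containers} for $Q$ together with its neighbors in $\Lambda$. The number of pairs and the size of $U$ are as required. Property 2.\ holds because $\partial P\subseteq\partial Q\cup\partial(P\sd Q)$.

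For $j=0$, the set $P\sd Q$ is itself counted by $L_0(Q)$ whenever $P\in\mathscr B_0(Q)$. Hence $|\mathscr P|\leq\sum_{Q\in\mathscr N_0}L_0(Q)\leq\exp(Km\gamma_0)$, and we take the pairs $(P,\ends(P))$ for $P\in\mathscr P$.
\end{proof}

\subsection{Combining Local Counting Estimates}

We now multiply the local estimates over a tree. Following \cite{Str26}, we bound a sum of exponential weights first and extract a count only at the end.

\begin{proposition}\label{prop:cover}
For all $n\geq1$ and $j\geq0$ there is a map $\pi_j:\mathscr A_n\to2^\Lambda$ such that:
\begin{enumerate}
\item $|A\sd\pi_j(A)|\leq n\rho_j$ for every $A\in\mathscr A_n$.
\item $\pi_0(A)=A$, and $\pi_j(A)=\varnothing$ whenever $\psi_j>n$.
\item $\pi_j$ takes at most $\exp(Kn\gamma_j)$ values.
\end{enumerate}
In particular, $|\mathscr A_n|\leq e^{Kn}$.
\end{proposition}
\begin{proof}
For each $A\in\mathscr A_n$ fix an $n$-tree $T$ representing it, and write $m_u=|\partial P_u|$. Give each node an \emph{anchor} $x_u\in P_u$ as follows. The anchor of the root is $o$. For a child $u'$ of $u$, take an edge of $\partial P_u\cap\partial P_{u'}$ and let $x_{u'}$ be its end in $P_{u'}$. Let $(Q_u,U_u)\in\mathscr K_j(m_u,x_u)$ be the pair that Proposition~\ref{prop:sketch}.2 gives for $P_u$. The anchors of the children of $u$ lie in $\ends(P_u)\subseteq U_u$.

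Call $u$ \emph{selected} if $|P_u|\geq2^j$. Let $T'$ be the possibly empty subtree consisting of the selected nodes and their ancestors, and define
\[
\pi_j(A)=\mathop{\triangle}_{u\in T'}Q_u.
\]
A node of $T'$ contributes an error of at most $m_u\rho_j$. Any other node contributes at most $|P_u|\leq r_jm_u\leq m_u\rho_j$, by~\eqref{eq:small} and~\eqref{eq:rho}. Since $\sum_um_u\leq n$, we have 1. For $j=0$ every node is selected and $Q_u=P_u$. In general a selected node has $m_u\geq\psi_j$, so there are at most $n/\psi_j$ of them. This gives 2.

For 3.\ we may assume $n\geq\psi_j$. Let $k=\lceil j\ln2/\ln(1+\eta)\rceil$. By Definition~\ref{def:tree}.3, at most $2^{-j}n$ nodes have depth at most $\tau-k$. The path from a selected node to the root has at most $k$ nodes of greater depth. Therefore
\begin{equation}\label{eq:nodes}
|T'|\leq2^{-j}n+\frac{kn}{\psi_j}\leq\frac{Kn\gamma_j}{(j+1)^4}.
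\end{equation}

Define a \emph{record at $x$} recursively. It consists of the vertex $x$, an integer $m\geq1$, a pair $(Q,U)\in\mathscr K_j(m,x)$, and a finite, possibly empty multiset of records at vertices of $U$. Thus a record is a finite labeled rooted tree. If $T'$ is nonempty, its labels $(x_u,m_u,Q_u,U_u)$ form a record at $o$, and this record determines $\pi_j(A)$.

Let $W=\max\{\exp(K_1(j+1)^4),\gamma_j,\gamma_j^2\}$ and $z=\gamma_j^2/(2W)$, so that $0\leq\ln(1/z)\leq K(j+1)^4$. The \emph{mass} of a record is the product of $z\exp(-(K_1+2)m_u\gamma_j)$ over its nodes $u$.

\begin{claim}\label{claim:mass}
For every $x\in\Lambda$, the records at $x$ have total mass at most $\gamma_j/(2W)$.
\end{claim}
\begin{proof}[Proof of Claim]
We prove this for records with at most $t$ levels, by induction on $t$. There are none for $t=0$. Assume the bound for $t$. Since $\gamma_j/(2W)\leq1/2$, each record with at most $t$ levels has a mass $w\leq1/2$, and so $(1-w)^{-1}\leq e^{2w}$. Fix $m$ and $(Q,U)$. The total mass of all multisets of such records at vertices of $U$ is the product of the factors $(1-w)^{-1}$. It is therefore at most
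\[
\exp\left(2|U|\cdot\frac{\gamma_j}{2W}\right)\leq e^{m\gamma_j}.
\]
Summing over $m$ and $(Q,U)$, the records at $x$ with at most $t+1$ levels have total mass at most
\[
\sum_{m\geq1}e^{K_1m\gamma_j}\cdot ze^{-(K_1+2)m\gamma_j}\cdot e^{m\gamma_j}=z\sum_{m\geq1}e^{-m\gamma_j}\leq\frac z{\gamma_j}=\frac{\gamma_j}{2W}.\qedhere
\]
\end{proof}

By~\eqref{eq:nodes}, every record arising from $\mathscr A_n$ has mass at least
\[
z^{|T'|}e^{-(K_1+2)n\gamma_j}\geq\exp(-Kn\gamma_j).
\]
By Claim~\ref{claim:mass} there are at most $\exp(Kn\gamma_j)$ such records. The empty subtree contributes at most one more value of $\pi_j$. This is absorbed into the constant, since $n\gamma_j\geq\psi_j\gamma_j\geq1/K$.
\end{proof}

The next lemma is a standard chaining argument, as in \cite{FFS84,DZ24}. This is where we need $a>4$.

\begin{lemma}\label{lem:chain}
For every $\kappa>0$ there is $c=c(\Delta,c_0,a,\eta,\kappa)>0$ such that the following holds for $\eps\leq c$. If random variables $(X_A)_{A\subseteq\Lambda}$ satisfy $X_\varnothing=0$ and~\eqref{eq:subg}, then with probability at least $1-e^{-c/\eps^2}$,
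\[
|X_A|\leq\kappa n\qquad\text{for all }n\geq1\text{ and }A\in\mathscr A_n.
\]
\end{lemma}
\begin{proof}
The families $\mathscr A_n$ increase with $n$, so it suffices to prove the bound $\kappa n/2$ when $n$ is a power of two. As $a>4$, we can define $\kappa'>0$ by $\kappa'\sum_{j\geq0}(j+1)^{3-a}=\kappa/2$. For a power of two $n\geq\psi_j$, say that $(n,j)$ \emph{fails} if some $A\in\mathscr A_n$ has
\[
\bigl|X_{\pi_j(A)}-X_{\pi_{j+1}(A)}\bigr|>\kappa'n(j+1)^{3-a}.
\]
If no pair fails, then telescoping and Proposition~\ref{prop:cover}.2 give the desired bound.

By Proposition~\ref{prop:cover} and~\eqref{eq:scales}, there are at most $\exp(Kn\gamma_j)$ pairs $(\pi_j(A),\pi_{j+1}(A))$, and the two sets in a pair differ in at most $3n\rho_j$ vertices. Note that $(j+1)^{6-2a}/\rho_j=\gamma_j/K_0$. So by~\eqref{eq:subg}, the probability that $(n,j)$ fails is at most
\[
2\exp\left(Kn\gamma_j-\frac{(\kappa')^2n\gamma_j}{24K_0\eps^2}\right)\leq2\exp\left(-\frac{(\kappa')^2n\gamma_j}{48K_0\eps^2}\right)
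\]
once $\eps$ is small. For fixed $j$, list the powers of two $n\geq\psi_j$ in increasing order with index $i=0,1,\ldots$. By~\eqref{eq:scales}, the $i$th of them satisfies $n\gamma_j\geq2^i(j+1)^5/K$. Hence, for some $c'>0$, the total failure probability is at most
\[
2\sum_{i,j\geq0}\exp\bigl(-c'2^i(j+1)^5/\eps^2\bigr).
\]
This is at most $e^{-c/\eps^2}$ when $c$ is small enough and $\eps\leq c$.
\end{proof}

\begin{proof}[Proof of Main Result]
Take $\eta=1/8$ and $\kappa=1/4$, and let $X_A=F(h^A)-F(h)$. By Lemmas~\ref{lem:dz} and~\ref{lem:chain}, with probability at least $1-e^{-c/\eps^2}$ we have $X_A\leq n/4$ for all $n$ and all $A\in\mathscr A_n$. Fix such a field $h$.

To each configuration $\sigma$ with $\sigma_o=-1$, assign a pair $(n,A)$ by applying Lemma~\ref{lem:assign} to $M=\{x\mid\sigma_x=-1\}$. Reversing both spins and field on $A$ leaves the field energy unchanged, so
\[
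H_h(\sigma)-H_{h^A}(\sigma^A)=2\bigl(|\partial M|-|\partial(M\sd A)|\bigr)=2\bigl(|\partial A|-2|\partial A\setminus\partial M|\bigr)\geq\frac n2.
\]
Consequently
\[
\mu^+_{\Lambda,h}(\sigma)\leq e^{-\beta n/2+\beta X_A}\,\mu^+_{\Lambda,h^A}(\sigma^A)\leq e^{-\beta n/4}\,\mu^+_{\Lambda,h^A}(\sigma^A).
\]
For fixed $A$ the map $\sigma\mapsto\sigma^A$ is injective. So the configurations assigned to $(n,A)$ have total probability at most $e^{-\beta n/4}$. By Proposition~\ref{prop:cover},
\[
\mu^+_{\Lambda,h}(\sigma_o=-1)\leq\sum_{n\geq1}e^{Kn}e^{-\beta n/4}\leq e^{-\beta/8}
\]
for all sufficiently large $\beta$. This proves the stated estimate.

Letting $\Lambda\uparrow V$ and decreasing $c$ if necessary, we obtain $\Ex\,\mu_h^+(\sigma_o=-1)\leq1/4$. By the symmetry $h\mapsto-h$ we also have $\Ex\,\mu_h^-(\sigma_o=-1)\geq3/4$. Thus $\mu_h^+\neq\mu_h^-$ with positive probability. Changing finitely many coordinates of $h$ multiplies both measures by the same positive local function, up to normalization, and so does not affect whether they are equal. Kolmogorov's zero-one law now gives $\mu_h^+\neq\mu_h^-$ almost surely.
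\end{proof}

\begin{remark}\label{remark:ext}
Apart from independence and symmetry, the law of the field entered only through~\eqref{eq:subg}. The same inequality follows from McDiarmid's bounded differences inequality when the $h_x$ are independent, symmetric, and bounded by one. So the main result also holds for such fields, including uniformly random signs. One may also give the edges arbitrary couplings in an interval $[1,J]$. With $\eta=1/(4+4J)$, the energy gained by a reversal is at least $2(n/2-\eta n-J\eta n)=n/2$, and the rest of the proof is the same. The constant $c$ then depends on $J$.
\end{remark}

\section{Uniqueness Under Quadratic Growth}\label{sec:lb}

For the recurrent half of Theorem~\ref{thm:transitive} we need the theorem of Aizenman and Wehr \cite{AW90} on graphs other than $\mathbb Z^2$. We use their comparison of free energies, together with a small shift of the field as in \cite{Cha18}. We include the argument for completeness.

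\begin{theorem}\label{thm:unique}
Let $G$ be an infinite, connected, locally finite, vertex-transitive graph whose balls of radius $r$ have $O(r^2)$ vertices. Then for all $\eps,\beta>0$ we have $\mu_h^+=\mu_h^-$ almost surely.
\end{theorem}
\begin{proof}
Let $v_r$ be the size of a ball of radius $r$. Since $\sqrt{v_r}=O(r)$, the differences $\sqrt{v_{r+1}}-\sqrt{v_r}$ are bounded along some infinite sequence of radii. Along that sequence $v_{r+1}-v_r=O(\sqrt{v_r})$. So there are a constant $C$ and balls $S_k$ with $|S_k|\to\infty$ and $|\partial S_k|\leq C\sqrt{|S_k|}$.

For a finite set $S\ni x$, let $D_x^S(h)\in[0,2]$ be the mean of $\sigma_x$ under $\mu^+_{S,h}$ minus its mean under $\mu^-_{S,h}$. By the FKG inequality, this decreases to its infinite-volume counterpart $D_x(h)$ as $S\uparrow V$. By transitivity, $\delta=\Ex D_x$ does not depend on $x$. Since $\mu_h^+$ stochastically dominates $\mu_h^-$, it suffices to prove $\delta=0$.

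Put $\overline D_k(h)=|S_k|^{-1}\sum_{x\in S_k}D_x(h)$. We first check that $\overline D_k\to\delta$ in $L^2$. Replace each $D_x$ by $D_x^{S}$, where $S$ is the ball of radius $R$ around $x$. By transitivity, the $L^2$ error tends to zero as $R\to\infty$, uniformly in $x$. For fixed $R$, the new variables are independent at vertices more than $2R$ apart, so the variance of their average over $S_k$ tends to zero. This proves the convergence.

Now let $h^t=h+t|S_k|^{-1/2}\mathbf 1_{S_k}$. The density of the law of $h^t$ with respect to that of $h$ has $L^2$ norm $e^{t^2/2}$. By the Cauchy--Schwarz inequality, $\Ex\,\overline D_k(h^t)\to\delta$ uniformly for $t$ in any bounded interval $[0,t_0]$.

Let $\Gamma_k(h)$ be $\beta^{-1}$ times the logarithm of the ratio of the plus and minus partition functions in $S_k$. The boundary condition affects only the edges of $\partial S_k$, so $|\Gamma_k|\leq2|\partial S_k|$. On the other hand,
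\[
\frac{d}{dt}\Gamma_k(h^t)=\frac{\eps}{\sqrt{|S_k|}}\sum_{x\in S_k}D_x^{S_k}(h^t)\geq\eps\sqrt{|S_k|}\;\overline D_k(h^t).
\]
Integrate over $[0,t_0]$, take expectations, and let $k\to\infty$. This gives $\eps t_0\delta\leq4C$. As $t_0$ is arbitrary, $\delta=0$.
\end{proof}

\section{Applications to Transitive Graphs and Potts Models}\label{sec:app}

We finish with Theorems~\ref{thm:transitive} and~\ref{thm:potts}. The first uses two known facts about transitive graphs. The dichotomy below is due to Gromov, Trofimov, and Varopoulos; see \cite[Section~5]{Woe00}. The isoperimetric inequality is due to Coulhon and Saloff-Coste \cite{CSC93} for Cayley graphs; see \cite{LMS08} for all transitive graphs.

\begin{lemma}[\cite{Woe00,CSC93,LMS08}]\label{lem:structure}
Let $G$ be an infinite, connected, locally finite, vertex-transitive graph whose balls of radius $r$ have $v_r$ vertices.
\begin{enumerate}
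\item If $G$ is recurrent then $v_r=O(r^2)$, and if $G$ is transient then $v_r=\Omega(r^3)$.
\item Every finite nonempty $S$ satisfies $|\partial S|\geq|S|/(2r)$, where $r$ is the least radius with $v_r\geq2|S|$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:transitive}]
If $G$ is recurrent, combine Lemma~\ref{lem:structure}.1 with Theorem~\ref{thm:unique}. If $G$ is transient, the two parts of Lemma~\ref{lem:structure} give $|\partial S|=\Omega(|S|^{2/3})$. So~\eqref{eq:iso} holds with $a=5$ and some $c_0>0$, and the main result applies.
\end{proof}

For the Potts model we rotate colors instead of reversing signs, as in \cite{DZ24}.

\begin{proof}[Proof of Theorem~\ref{thm:potts}]
Take $\eta=1/(4q)$ and $\kappa=1/(8q)$. For $A\subseteq\Lambda$ and a nonzero $k\in\mathbb Z/q\mathbb Z$, define
\[
\sigma^{A,k}_x=\sigma_x+k\mathbf 1_A(x),\qquad h^{A,k}_{x,i}=h_{x,\,i-k\mathbf 1_A(x)},\qquad X_A^k=F(h^{A,k})-F(h).
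\]
Here $F$ is $\beta^{-1}$ times the logarithm of the Potts partition function.

Given the field outside $A\sd A'$, the fields $h^{A,k}$ and $h^{A',k}$ have the same law. The gradient of $F$ in the $q$ coordinates at any one vertex is $\eps$ times a probability vector, so it has norm at most $\eps$. Hence the proof of Lemma~\ref{lem:dz} gives~\eqref{eq:subg} for each process $(X^k_A)_A$. By Lemma~\ref{lem:chain} and a union bound over $k$, with probability at least $1-e^{-c/\eps^2}$ we have $X_A^k\leq n/(8q)$ for all $k$, all $n$, and all $A\in\mathscr A_n$. Fix such a field.

Given $\sigma$ with $\sigma_o\neq0$, apply Lemma~\ref{lem:assign} to $M=\{x\mid\sigma_x\neq0\}$ to obtain $(n,A)$. Each edge of $\partial A\cap\partial M$ has ends of different colors, and these colors become equal for exactly one nonzero $k$. Each edge of $\partial A\setminus\partial M$ raises the energy by at most one. The other edges and the field energy are unaffected. So for some $k$,
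\[
H_h(\sigma)-H_{h^{A,k}}(\sigma^{A,k})\geq\frac{n/2-\eta n}{q-1}-\eta n=\frac{n}{4(q-1)}\geq\frac n{4q}.
\]
It follows that $\mu^0_{\Lambda,h}(\sigma)\leq e^{-\beta n/(8q)}\mu^0_{\Lambda,h^{A,k}}(\sigma^{A,k})$. For fixed $A$ and $k$ the map $\sigma\mapsto\sigma^{A,k}$ is injective, so Proposition~\ref{prop:cover} gives
\[
\mu^0_{\Lambda,h}(\sigma_o\neq0)\leq q\sum_{n\geq1}e^{Kn}e^{-\beta n/(8q)}\leq e^{-c\beta}
\]
when $c$ is small enough and $\beta\geq1/c$.
\end{proof}

\end{document}
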